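\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\renewcommand{\d}{\,{\rm d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Maxwell-Dirac with small charge]{Global regularity for the Maxwell-Dirac system on $\R^{1+3}$ with small charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

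\begin{document}

\begin{abstract}
The Maxwell-Dirac system has an indefinite energy, and in three space dimensions its conserved charge is exactly scale invariant. Estimates in wave-Sobolev spaces give a local theory for all regularities above that of the charge, but they do not allow the conservation law to be used. We prove that there is an absolute constant $Q_0>0$ such that all smooth data with total charge less than $Q_0$ have a global smooth solution. The mass and the electromagnetic field are arbitrary, and no symmetry, decay or further smallness is assumed. For data of any finite charge, every singular point at the first singular time absorbs charge at least $Q_0$, so there are only finitely many such points. The proof gives an a priori bound for the integral of the Dirac current along all causal curves. It is based on a gauge covariant Kirchhoff formula in which neither the spinor nor the current is differentiated.
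\end{abstract}

\maketitle
\tableofcontents

\section{The Maxwell-Dirac system}\label{A}

Give $\R^{1+3}$ the metric $\operatorname{diag}(-1,1,1,1)$ and write $\square=-\partial_t^2+\Delta$. In terms of the Pauli matrices $\boldsymbol\sigma^j$, set
$$
\boldsymbol\alpha^0=I,\qquad
\boldsymbol\alpha^j=\begin{pmatrix}\boldsymbol\sigma^j&0\\0&-\boldsymbol\sigma^j\end{pmatrix},\qquad
\boldsymbol\beta=\begin{pmatrix}0&I\\I&0\end{pmatrix}.
$$
The Maxwell-Dirac system in Lorenz gauge, for a $\C^4$-valued spinor $\Psi$ of mass $M\ge0$ and a real potential $A$, is
\begin{equation}\label{MD}
(-i\boldsymbol\alpha^\mu\partial_\mu+M\boldsymbol\beta)\Psi=A_\mu\boldsymbol\alpha^\mu\Psi,
\qquad \square A_\mu=-J_\mu,\qquad J^\mu=\Psi^*\boldsymbol\alpha^\mu\Psi .
\end{equation}
The data are $(\Psi,A,\partial_tA)$ at $t=0$. If they satisfy Gauss's law and the condition $\partial^\mu A_\mu=0$, then both persist, and $F={\rm d}A$ solves Maxwell's equations. Our results hold with or without these constraints.

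\begin{definition}
The \emph{charge} of a solution is the conserved quantity $\norm{\Psi(t)}_{L^2}^2$.
\end{definition}

Since the energy has no sign, the charge is the natural quantity on which to base a global theory. This has been done in one dimension by Chadam \cite{Ch} and in two by D'Ancona and Selberg \cite{DS}. In those cases the problem is subcritical. On $\R^{1+3}$ the charge is invariant under the scaling of the massless system, and the corresponding question is whether small charge implies global regularity.

The main tools for such questions have been bilinear estimates in wave-Sobolev spaces, whose product law was charted by D'Ancona, Foschi and Selberg in \cite{Atlas}. The same authors \cite{DFS} found the null structure of \eqref{MD} and proved local well-posedness for spinors in $H^s$, $s>0$. Their estimates lose a logarithm at $s=0$, and they singled out small data at a scale invariant regularity as an open problem. Below $s=0$ the system is ill-posed \cite{ST}. In dimensions $n\ge4$, where the critical norm is not conserved, Gavrus and Oh \cite{GO} have treated small critical data for the massless system. The global existence theorems on $\R^{1+3}$ for open sets of data \cite{CC,Ge,FST,Ps,HIS,CL} require smallness in weighted Sobolev norms of high order.

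Here we show that smallness of the charge alone is enough. The estimates are carried out in physical space, on light cones. The use of the radial gauge on a cone comes from Eardley and Moncrief \cite{EM}; see also \cite{KR}. Removing derivatives from a retarded field by means of the matter equation is an idea of Glassey and Strauss \cite{GS} for the Vlasov-Maxwell system. (For that system, which has a positive energy, a proof of large data regularity has appeared in the preprint \cite{OA}.) We also use the two-spinor calculus of \cite{PR}, the integral curves of the Dirac current as in \cite{TT}, and Hedberg's device \cite{He} of splitting a potential at the scale where two bounds agree.

We write $X\lesssim Y$ if $X\le CY$ with an absolute constant, and $X\sim Y$ if also $Y\lesssim X$. In identities, $c$ stands for a nonzero absolute constant that may change from line to line. Dyadic numbers are of the form $2^j$, $j\in\Z$.

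\section{The regularity theorem}\label{B}

\subsection{Small charge}

Our main result is the following.

\begin{theorem}\label{T:main}
There is an absolute constant $Q_0>0$ with this property. Let $M\ge0$, and let the data for \eqref{MD} belong to $C^\infty(\R^3)$, with
$$\norm{\Psi(0)}_{L^2(\R^3)}^2<Q_0.$$
Then \eqref{MD} has a unique solution in $C^\infty(\R^{1+3})$.
\end{theorem}

\begin{remark}
If the spinor is normalized in $L^2$ and the coupling constant is restored, the hypothesis says that the fine structure constant is below an absolute threshold. It is then no condition on the state at all. We have not computed the threshold.
\end{remark}

\begin{remark}
Theorem \ref{T:main} concerns regularity. It does not assert well-posedness for data that are merely in $L^2$, or decay as $t\to\infty$.
\end{remark}

\subsection{Large charge}

We do not know whether singularities occur for large charge, but they can only form by concentration.

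\begin{theorem}\label{T:large}
Let $(\Psi,A)$ be a smooth solution on $[0,t_*)\times\R^3$. If it does not extend smoothly to a neighborhood of $(t_*,x_*)$, then
$$\int_{\abs{x-x_*}\le t_*-t}\abs{\Psi(t,x)}^2\d x\ge Q_0\qquad\text{for all }0\le t<t_*.$$
In particular, there are at most $\norm{\Psi(0)}_{L^2}^2/Q_0$ such points $x_*$.
\end{theorem}

Indeed, if the inequality fails at some time, it also fails for a slightly larger ball. Cut off the spinor between the two balls, and apply Theorem \ref{T:main} and finite speed of propagation.

\subsection{The trace norm}

For vectors $v,v'\in\R^{1+3}$ put $(v,v')=2(v^0v'^0-\sum_jv^jv'^j)$. This is nonnegative when both are future causal, as $J$ always is.

\begin{definition}
The \emph{trace norm} $Y$ of a future causal vector field $J$ on a time interval is given by
$$Y^2=\sup\int\bigl(J(x(t)),\dot x(t)\bigr)\d t,$$
where the supremum is over future directed causal curves $x(t)$ within that interval.
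\end{definition}

This quantity is Lorentz invariant and gauge invariant, and it scales like the $\dot H^1$-norm of the spinor. By finite speed of propagation and time reversal, it suffices to prove Theorem \ref{T:main} for compactly supported data and $t\ge0$. Local existence and uniqueness being standard, it follows from the next two results. In both, $(\Psi,A)$ is a smooth solution on $[0,t_*)$, $t_*<\infty$, with compactly supported data.

\begin{theorem}\label{T:trace}
If the charge is less than $Q_0$, then $J$ has finite trace norm on $[0,t_*)$.
\end{theorem}

\begin{theorem}\label{T:cont}
If $J$ has finite trace norm on $[0,t_*)$, then the solution extends smoothly past $t_*$.
\end{theorem}

\subsection{Outline of paper}

For charge $Q$ we aim at an inequality $Y\le C(\text{data})+CQY$. In \S\ref{N} we write the current as a superposition of point charges and compute the field of one of them. In \S\ref{K} we represent the spinor by an integral over its past light cone. The terms that are linear in the field are estimated there, and the quadratic term is split into a radiative part and a Coulomb part.

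A finite trace norm provides a bounded function $T$ on space-time that increases along causal curves. Each interaction will be bounded by an increment of $T$, and the difficulty is to avoid using the same increment many times. In \S\ref{F} we bound the field by increments of $T$, and in \S\ref{D} we show how to add up increments at different scales. The radiative part is estimated in \S\ref{R} and the Coulomb part in \S\ref{C}. Theorems \ref{T:trace} and \ref{T:cont} are proved in \S\ref{Z}.

\section{Notation and preliminaries}\label{N}

\subsection{Spinors}

From now on $x,y,p$ are points of space-time. We identify a vector $v$ with the hermitian matrix $v^0+\sum v^j\boldsymbol\sigma^j$, so that
$$\det(v+v')=\det v+(v,v')+\det v'.$$
Future causal vectors are the matrices $v\ge0$, and $p\le p'$ is the causal order. Future null vectors have the form $\zeta\zeta^*$ with $\zeta\in\C^2$. For $\alpha,\beta\in\C^2$ let $\ip\alpha\beta=\alpha^1\beta^2-\alpha^2\beta^1$, and abbreviate $\psi_\alpha=\ip\alpha\psi$. Extending $(\cdot,\cdot)$ complex bilinearly, we have
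\begin{gather}
(\alpha\beta^*,\alpha'\beta'^*)=\ip\alpha{\alpha'}\overline{\ip\beta{\beta'}},\qquad
\ip\alpha\beta\zeta+\ip\beta\zeta\alpha+\ip\zeta\alpha\beta=0,\label{N:1}\\
\abs{(v,\alpha\beta^*)}^2\le(v,\alpha\alpha^*)(v,\beta\beta^*),\qquad
(v,v')\le2(v_{11}v'_{22}+v_{22}v'_{11}),\label{N:2}
\end{gather}
where $v,v'\ge0$ and the entries refer to any orthonormal basis of $\C^2$.

The invariant measure on the future null cone is denoted ${\rm d}z$. Up to a constant it is the image of Lebesgue measure under $\zeta\mapsto\zeta\zeta^*$. It also equals $c\,r\d r\d\omega$ if $z=rP_\omega$, where $P_\omega$, $\omega\in\mathbb S^2$, are the orthogonal projections of rank one.

For $X>0$, let $S(X)$ be the set of future null $z$ such that $X-z$ is future null. A Lorentz transformation and a dilation reduce $X$ to $I$; we call this the \emph{frame of $X$}. In this frame $S(X)=\{P_\omega\}$, and we let ${\rm d}S$ be the uniform probability measure. For $v\ge0$, $v\neq0$,
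\begin{equation}\label{N:3}
\text{the set $\{z\in S(X)\colon (v,z)\le\eta\,(v,X)\}$ has measure $O(\eta)$,}
\end{equation}
and likewise with $X-z$ in place of $z$. Note also that
\begin{equation}\label{N:4}
0<X'\le X\quad\Longrightarrow\quad X'\ge\frac{\det X'}{\det X}\,X .
\end{equation}
Throughout,
$$\ve=\tfrac1{100},\qquad \varphi(u)=\min(u^\ve,u^{-\ve}),\qquad \Phi(u)=u\varphi(u).$$

\subsection{Superpositions of point charges}\label{N:setting}

In \S\S\ref{N}--\ref{C} we fix a time $t'$ and a measure $q$, of total mass $Q$, on a family of timelike curves $w(\tau)$, $\tau\in\R$. We call these curves \emph{lines}. They are parametrized by time, smooth for $\tau\le t'$, at rest for $\tau\ge t'$, and straight with speed at most $\frac12$ in the distant past. We assume that the current
$$\J=\iint\dot w(\tau)\,\delta_{w(\tau)}\d\tau\d q(w)$$
is smooth and compactly supported in space for $t\le t'$, and that its trace norm $Y$ on $(-\infty,t']$ is finite.

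Let $w[p]$ be the point where $w$ meets the past light cone of $p$, and put $n_w=p-w[p]$. For $p^0\le t'$,
\begin{equation}\label{N:5}
\int f(z)\,\J(p-z)\d z=c\int f(n_w)\frac{\dot w}{(\dot w,n_w)}\d q(w).
\end{equation}
In particular the flux $\int(\J(p-z),z)\d z$ is $O(Q)$. The same is true for the part of a future cone that lies in $t\le t'$. The lines that meet a given curve form a null set and will be ignored.

Let $T_0(p)$ be the supremum of $\int(\J,\dot x)\d t$, taken over the part in $t\le t'$ of causal curves ending at $p$, and set
$$T_1(p)=\frac1Q\int T_0(w[p])\d q(w),\qquad T=T_0+T_1.$$
These functions are nondecreasing in the causal order, and $0\le T\le2Y^2$. The increment of $T_0$ along a causal curve in $t\le t'$ is at least the integral of $\J$ along it.

We also fix a smooth timelike curve $x(t)$, defined on a compact interval in $t\le t'$, and a spinor $o(t)$ with $oo^*\le\dot x$. The norm $L^2_t$ refers to this interval. Finally, $\psi$ denotes a $\C^2$-valued field that vanishes for early times and satisfies
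\begin{equation}\label{N:6}
\abs{\psi_\alpha}^2\lesssim(\J,\alpha\alpha^*)\qquad\text{for all }\alpha\in\C^2.
\end{equation}
In integrals with respect to $z=\zeta\zeta^*$, fields are evaluated at $x(t)-z$ unless another point is shown.

\subsection{Two lemmas on causal curves}

\begin{lemma}\label{L:ruled}
For a line $w$ let $y(t)=w[x(t)]$, $z=x-y$ and $\Theta_w=(\dot x,\dot y)/(\dot x,z)$. For $0\le s\le1$, the velocity of the curve $x-sz$ is at least $s(1-s)\Theta_wz$. Moreover,
\begin{equation}\label{N:7}
\int f(z)(\J,\dot x)\d z=c\int f(x-w[x])\,\Theta_w\d q(w).
\end{equation}
\end{lemma}

\begin{proof}
Since $z$ stays null, $(\dot x,z)=(\dot y,z)$. Hence $v=(1-s)\dot x+s\dot y$ has $(v,z)=(\dot x,z)$ and $\det v\ge s(1-s)(\dot x,\dot y)$. Now $v-\theta z\ge0$ as long as $\theta\le\det v/(v,z)$. The identity is \eqref{N:5}.
\end{proof}

The second lemma uses the fact that the charges crossing one generator of a cone are ordered.

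\begin{lemma}\label{L:order}
Fix $p$ with $p^0\le t'$ and $0<\kappa\le\eta\le1$, and put
$$N_w=\int_1^{1+\kappa}(\J(p-sn_w),n_w)\d s.$$
Let $Z=\{rP_\omega\colon\omega\in\Omega,\ r\in I_\omega\}$, where each $I_\omega\subset[\rho,2\rho]$ is an interval of length at most $\eta\rho$. Then
$$q\{w\colon n_w\in Z,\ N_w\le N\}\lesssim N\rho^2\abs\Omega\,\eta/\kappa .$$
Also, if $w(\tau)\le p-(1+\kappa)n_w$, then $N_w\le T_0(w[p])-T_0(w(\tau))$.
\end{lemma}

\begin{proof}
By \eqref{N:5}, the distribution of $n_w$ is $c\,r^2j\d r\d\omega$ with $j=(\J(p-rP_\omega),P_\omega)$, and $N_w$ is the integral of $j$ from $r$ to $(1+\kappa)r$. Cut $I_\omega$ into $O(\eta/\kappa)$ intervals of length $\kappa\rho$. In each of them the points with $N_w\le N$ have $j\d r$-measure at most $N$, as one sees by considering the first such point. For the last assertion, go from $w(\tau)$ to $p-(1+\kappa)n_w$ and then along the generator to $w[p]$.
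\end{proof}

\subsection{The geometry of one line}\label{N:line}

Fix $x$ and a line $w$. Write $w[x]=w(\tau_0)$ and $n_0=x-w[x]$. For $\tau<\tau_0$ define
\begin{gather*}
X=x-w(\tau),\qquad \sigma=\det X,\qquad g=w(\tau_0)-w(\tau),\\
\lambda=\frac{\sigma}{(X,n_0)}=\frac1{\tr(X^{-1}n_0)},\qquad
\kappa=1-\frac1\lambda=\frac{\det g}\sigma,\qquad m=\lambda n_0,\qquad K=X-m.
\end{gather*}
Thus $m\in S(X)$, and $x-m$ is the earliest point on the generator through $w[x]$ that can be reached from $w(\tau)$. As $\tau$ decreases, $\sigma$ increases from $0$ to $\infty$ and $\lambda$ from $1$ to $\infty$. Since $g=K+\kappa m$,
\begin{equation}\label{N:8}
K\le g,\qquad \kappa X\le g\le X .
\end{equation}

The spheres $S(X)$ foliate the cone, so all of these quantities may be regarded as functions of $z$, through $w(\tau)=w[x-z]$. We write
$$n=X-z=\nu\nu^*,\qquad m=\mu\mu^*,\qquad h=(z,m)/\sigma .$$
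Then $(n,z)=\sigma$ and $(n,m)=(1-h)\sigma$. In the frame of $X$, the angle between $z$ and $m$ is comparable to $h^{1/2}$, and so is the angle between $n$ and $K$. We have
\begin{equation}\label{N:9}
{\rm d}z=c\,(\dot w,n)\d\tau\d S,\qquad\text{and}\qquad
\frac{{\rm d}s}s=\frac{(\dot w,n)}\sigma\,\abs{{\rm d}\tau}\quad\text{along a generator }s\mapsto sz .
\end{equation}
Lengths along a generator are always measured by ${\rm d}s/s$.

The field of the line will enter through
\begin{equation}\label{N:10}
\Lambda_{w,\beta}=\frac{(\dot w,\beta\nu^*)}{(\dot w,n)\overline{\ip\zeta\nu}},
\qquad\text{which satisfies}\quad
\abs{\Lambda_{w,\beta}}^2\le\frac{(\dot w,\beta\beta^*)}{(\dot w,n)\,\sigma},
\end{equation}
and through
$$b_w(z)=\int_0^1L_w(s)\d s,\qquad a_w(z)=L_w(1)-b_w(z).$$
Here $L_w(s)$ is the value of $\Lambda_{w,\zeta}$ with $\zeta$ replaced by $s^{1/2}\zeta$.

Keep $\zeta$ fixed, and let $n_s=\nu_s\nu_s^*=x-sz-w[x-sz]$ and $u_s=(n_s,z)$. Then $\partial_sn_s=-z+u_s\dot w/(\dot w,n_s)$, so \eqref{N:1} and \eqref{N:10} give
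\begin{equation}\label{N:11}
\partial_s\overline{\left(\frac{\ip{\nu_s}\beta}{\ip{\nu_s}\zeta}\right)}=\overline{\ip\zeta\beta}\,L_w(s),
\qquad \abs{L_w(s)}^2\le-\partial_s\frac1{u_s}.
\end{equation}
Taking $\beta=\mu$ we find
\begin{equation}\label{N:12}
b_w=\overline{\left(\frac{\ip\nu\mu}{\ip\zeta\nu\ip\mu\zeta}\right)},\qquad
a_w=\frac{(\dot w,\xi\nu^*)}{(\dot w,n)\overline{\ip\zeta\nu\ip\mu\zeta}},\qquad
\xi=\overline{\ip\mu\zeta}\,\zeta+\overline{\ip\mu\nu}\,\nu .
\end{equation}
Since $\ip\beta\xi=(X,\beta\mu^*)=(K,\beta\mu^*)$, we have $\xi\xi^*=\sigma K$. Hence
\begin{equation}\label{N:13}
\abs{b_w}^2=\frac{1-h}{h\sigma},\qquad \abs{a_w}^2\le\frac{(\dot w,K)}{(\dot w,n)\,h\sigma}.
\end{equation}

\subsection{The Coulomb set}

Let $g_{1/2}$ be the chord of $w$ from $w(\tau)$ to the later point at which $\sigma$ has half its value. Put
$$d_1=\frac{(\dot w,n)}{(\dot w,X)},\qquad d_2=\frac{(g_{1/2},n)}\sigma,\qquad d=\min(d_1,d_2).$$
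The number $d_2$ is comparable to the distance along the generator from $z$ to the sphere $S(X-g_{1/2})$. Indeed, if $s'z$ lies on that sphere, then in the frame of $X$
$$1-s'=\frac{(g_{1/2},n)-\det g_{1/2}}{(X-g_{1/2},z)},$$
and the eigenvalues of $g_{1/2}$ are at most $\frac12$. It follows that
\begin{equation}\label{N:14}
\parbox{10cm}{on a segment of a generator where $\sigma$ varies by a factor at most $2$, the set $\{d\le\eta\}$ has length $O(\eta)$.}
\end{equation}
For $d_2$ consider the outermost point of the set, and for $d_1$ use \eqref{N:9}.

\begin{definition}
Let $c_0>0$ be a small absolute constant. The \emph{Coulomb set} of $w$ is $\mathcal C_w=\{z\colon h\le c_0d\}$. We put
$$\fc_w=\chi_{\mathcal C_w}\abs{b_w},\qquad \fc=\int\fc_w\d q,\qquad \fa=\int\abs{a_w}\d q .$$
\end{definition}

We always have $d_2\le(g,n)/\sigma\le\kappa+h$ and $(\dot w,n)\lesssim(\dot w,K)+h(\dot w,X)$. Therefore
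\begin{equation}\label{N:15}
d\lesssim\kappa,\qquad h\lesssim c_0\kappa,\qquad (\dot w,n)\lesssim(\dot w,K)\qquad\text{on }\mathcal C_w .
\end{equation}
Moreover, for a large constant $C_1$, with $c_0C_1$ small,
\begin{equation}\label{N:16}
\fc_w(z)\lesssim\frac1{\abs I}\int_I\abs{a_w(sz)}\d s,\qquad z\in\mathcal C_w,\quad I=[1-C_1h,1+\eta],\quad0\le\eta\le3 .
\end{equation}
To see this, note that $\sigma(sz)\ge\sigma(z)/2$ on $I$, so that $\int_I\abs{L_w}^2\d s\lesssim1/\sigma$ by \eqref{N:11}. The mean of $\abs{L_w}$ on $I$ is then $O((C_1h\sigma)^{-1/2})$. On the other hand $\int_0^sL_w$ varies by $O(\sigma^{-1/2})$ on $I$, so its modulus stays comparable to $(h\sigma)^{-1/2}$.

\section{The representation formula}\label{K}

Let $D=\partial+iA$ and $F={\rm d}A$, and write $D_v$ for the derivative along a complex vector $v$. The Weyl equation with source $f$ can be written as
\begin{equation}\label{K:1}
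D_{\alpha\eta^*}\psi_\beta-D_{\beta\eta^*}\psi_\alpha=\ip\alpha\beta\,\overline{f_\eta}\qquad(\alpha,\beta,\eta\in\C^2),
\end{equation}
the left hand side being $-\frac12\ip\alpha\beta\,\eta^*(D_0+\boldsymbol\sigma^jD_j)\psi$. Attach a sign to each line, and assume that $F$ is the retarded field of the resulting signed current $J^\sharp$, which we suppose to be smooth.

\begin{theorem}\label{T:rep}
Let $\psi$ be a smooth solution of \eqref{K:1} that vanishes for early times. In the gauge where $A$ annihilates the radial vector field centered at $x$,
\begin{equation}\label{K:2}
\abs{\psi_o(x)}\lesssim E_1+E_2+\Bigl\lvert\int\bar a\,(\Lambda_o\psi_\zeta-a\psi_o)\d z\Bigr\rvert+\abs{I_f}.
\end{equation}
Here $(a,\Lambda_o)=c\int\pm(a_w,\Lambda_{w,o})\d q$, and with $\varrho=\ip\zeta o$,
\begin{align*}
E_1&=\int\abs{\psi_o}\int_0^1s^2(\J(x-sz),z)\d s\d z,\\
E_2&=\int(\J,\dot x)^{\frac12}(\J,z)^{\frac12}\int_0^1\abs{\psi_\zeta(x-sz)}\d s\d z,\\
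I_f&=\int\Bigl[\frac{D_{oo^*}\overline{f_\zeta}-i\bar a\varrho\overline{f_o}}{\bar\varrho}-i\Lambda_o\overline{f_\zeta}\Bigr]\d z .
\end{align*}
\end{theorem}

\subsection{The field}

Define the symmetric bilinear form $\phi$ by
$$F(\alpha\eta^*,\beta\vartheta^*)=\phi(\alpha,\beta)\overline{\ip\eta\vartheta}+\overline{\phi(\eta,\vartheta)}\ip\alpha\beta .$$
Maxwell's equations become
\begin{equation}\label{K:3}
\partial_{\alpha\eta^*}\phi(\beta,\vartheta)-\partial_{\beta\eta^*}\phi(\alpha,\vartheta)=c\ip\alpha\beta(J^\sharp,\vartheta\eta^*).
\end{equation}
The retarded potential at $y$ is $A^{\rm ret}(v)=c\int_{\C^2}(J^\sharp(y-\nu\nu^*),v)\d\nu$. Since it is divergence free,
$$\phi(\zeta,\beta)\overline{\ip\zeta\eta}=\partial_{\zeta\zeta^*}A^{\rm ret}(\beta\eta^*)-\partial_{\zeta\eta^*}A^{\rm ret}(\beta\zeta^*).$$
After division by $\overline{\ip\zeta\eta}$, the integrand on the right does not depend on $\eta$, so we may take $\eta=\nu$. The second term is then a derivative in $\nu$ along the complex lines $\nu+\C\zeta$, and its integral vanishes. By \eqref{N:5} we get
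$$\phi(\zeta,\beta)=\partial_{\zeta\zeta^*}\Lambda_\beta,\qquad
\Lambda_\beta(y)=c\int_{\C^2}\frac{(J^\sharp(y-\nu\nu^*),\beta\nu^*)}{\overline{\ip\zeta\nu}}\d\nu=c\int\pm\Lambda_{w,\beta}\d q .$$
The lines are straight in the distant past. So along a past null ray we have $\Lambda_\beta\to0$, $\phi=O(s^{-2})$ and $\partial\phi=O(s^{-3})$. Thus, at $y=x-z$,
$$\Lambda_o=\int_1^\infty\phi(\zeta,o)(x-sz)\d s,\qquad a=-\int_0^1s\,\phi(\zeta,\zeta)(x-sz)\d s .$$
The second formula says that $A(\zeta\beta^*)=a\overline{\ip\zeta\beta}$ in the radial gauge.

Regard functions on the cone as functions of $\zeta\in\C^2$. Let $\eth_\alpha$ and $\bar\eth_\alpha$ be the holomorphic and antiholomorphic derivatives in the direction $\alpha$. For fields restricted to the cone,
\begin{equation}\label{K:4}
D_{\alpha\zeta^*}=-\eth_\alpha+i\bar a\ip\zeta\alpha,\qquad D_{\zeta o^*}=-\bar\eth_o+ia\bar\varrho .
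\end{equation}
Differentiating the formulas for $a$ and $\Lambda_o$, using \eqref{K:3}, and integrating by parts in $s$, we obtain
\begin{align}
\eth_oa+\phi(\zeta,o)&=c\,\varrho\int_0^1s^2(J^\sharp(x-sz),z)\d s,\label{K:5}\\
\eth_\alpha\Lambda_o+\phi(\alpha,o)&=c\ip\zeta\alpha\int_1^\infty s\,(J^\sharp(x-sz),o\zeta^*)\d s.\label{K:6}
\end{align}

\subsection{The spinor}

Let $\dv\psi=\sum_j\partial\psi^j/\partial\zeta^j$. By \eqref{K:4}, the case $\eta=\zeta$ of \eqref{K:1} reads
\begin{equation}\label{K:7}
\dv\psi=i\bar a\psi_\zeta+\overline{f_\zeta}.
\end{equation}
Commuting \eqref{K:1} with $D_{oo^*}$, we find for $\Xi=D_{oo^*}\psi$ that
$$\dv\Xi=i\bar a\,\Xi_\zeta-i\bar\varrho\,\phi(\psi,o)+i\overline{\phi(\zeta,o)}\psi_o+D_{oo^*}\overline{f_\zeta},$$
while \eqref{K:1} and \eqref{K:4} give $\Xi_\zeta=(-\bar\eth_o+ia\bar\varrho)\psi_o-\varrho\overline{f_o}$.

Divide by $\bar\varrho$ and integrate over $\C^2$. By Cauchy's formula the left hand side becomes $\pi^2\int_0^\infty\Xi_o(x-s\,oo^*)\d s=\pi^2\psi_o(x)$. On the right we integrate the $\bar\eth_o$-term by parts, noting that $\varrho$ is constant in the direction $o$. The result is
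\begin{multline*}
\pi^2\psi_o(x)=\int_{\C^2}\biggl[\,i\overline{\Bigl(\frac{\eth_oa+\phi(\zeta,o)}\varrho\Bigr)}\psi_o-\abs a^2\psi_o-i\phi(\psi,o)\\
+\frac{D_{oo^*}\overline{f_\zeta}-i\bar a\varrho\overline{f_o}}{\bar\varrho}\biggr]\d\zeta .
\end{multline*}
The first term is $O(E_1)$, by \eqref{K:5}. In the third we insert \eqref{K:6} with $\alpha=\psi$, integrate by parts and use \eqref{K:7}. This is allowed since $\Lambda_o=O(\abs\zeta^{-1})$ and $\eth\Lambda_o=O(\abs\zeta^{-2})$. It yields
$$\int_{\C^2}\bigl[\bar a\Lambda_o\psi_\zeta-i\Lambda_o\overline{f_\zeta}\bigr]\d\zeta+O\Bigl(\int\abs{\psi_\zeta}\int_1^\infty s\,\abs{(J^\sharp(x-sz),o\zeta^*)}\d s\d z\Bigr).$$
Taking $sz$ and $1/s$ as new variables and using \eqref{N:2}, we see that the error is $O(E_2)$. This proves Theorem \ref{T:rep}.

\subsection{The linear terms}

Let $k(s)=(s(1-s))^{1/2}$ and $U(z)=\int_0^1k(s)(\J(x-sz),z)\d s$. By the Cauchy-Schwarz inequality, \eqref{N:6} and the flux bound,
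$$E_1^2+E_2^2\lesssim Q\int_0^1\frac{{\rm d}s}{k(s)}\int U\,(\J,\dot x)\d z .$$
Lemma \ref{L:ruled} shows that $\int\Theta_w(\J(x-sz),z)\d t\le Y^2/k(s)^2$ when $z=x-w[x]$. Hence, by \eqref{N:7},
\begin{equation}\label{K:8}
\norm{E_1}_{L^2_t}+\norm{E_2}_{L^2_t}\lesssim QY .
\end{equation}

\subsection{Splitting of the quadratic term}

Define
$$e_w=\Lambda_{w,o}\psi_\zeta-(a_w+\chi_{\mathcal C_w}b_w)\psi_o .$$
Then $\abs{\Lambda_o\psi_\zeta-a\psi_o}\lesssim\int\abs{e_w}\d q+\fc\abs{\psi_o}$. Using the definition once more to bound $\abs{a\psi_o}$, we get
\begin{equation}\label{K:9}
\abs a\,\abs{\Lambda_o\psi_\zeta-a\psi_o}\lesssim\int\bigl[(\fa+\fc)\abs{e_w}+\fc\,\abs{\Lambda_{w,o}\psi_\zeta}\bigr]\d q+\fc^2\abs{\psi_o}.
\end{equation}
We call the integral the \emph{radiative part} and the last term the \emph{Coulomb part}.

The expression $e_w$ has a null structure. Substitute $o=(\ip o\nu\zeta-\ip o\zeta\nu)/\ip\zeta\nu$, and note that $\Lambda_{w,\nu}=1/\overline{\ip\zeta\nu}$ does not depend on $\dot w$. By \eqref{N:12},
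$$
e_w=\begin{cases}
\displaystyle a_w\frac{\ip o\zeta}{\ip\zeta\nu}\psi_\nu-\frac{\ip o\xi}{\sigma\overline{\ip\mu\zeta}}\psi_\zeta&\text{outside }\mathcal C_w,\\[3mm]
\displaystyle \Lambda_{w,\zeta}\frac{\ip o\zeta}{\ip\zeta\nu}\psi_\nu-\frac{\ip o\zeta}{\sigma}\psi_\zeta&\text{on }\mathcal C_w .
\end{cases}
$$
Only $\psi_\nu$ and $\psi_\zeta$ appear. These components carry the flux through the future cone of $w(\tau)$ and the past cone of $x$, respectively. Outside $\mathcal C_w$ we apply \eqref{N:13} and $h\gtrsim d$, and on $\mathcal C_w$ we apply \eqref{N:10} and \eqref{N:15}. In view of \eqref{N:8}, both cases give
\begin{equation}\label{K:10}
\abs{e_w}\lesssim\frac1\sigma\Bigl[\frac{(\dot w,g)(\dot x,z)(\J,n)}{d\,(\dot w,n)}\Bigr]^{\frac12}
+\frac1\sigma\Bigl[\frac{(\dot x,g)(\J,z)}{h^{6/7}d^{1/7}}\Bigr]^{\frac12}.
\end{equation}

\section{The size of the field}\label{F}

For a single point charge, $a_w$ just fails to be locally square integrable on the cone. The next lemma shows that the superposition does better wherever $T$ varies little.

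\begin{lemma}\label{L:field}
There is an absolute $p_0>2$ with the following property. Let $X_0>0$, $\sigma_0=\det X_0$, and for $z\in S(X_0)$ set
$$\mathcal A(z)=\int\norm{a_w(sz)}_{L^{12/5}_s([1/8,1])}\d q(w).$$
Suppose that $E\subset S(X_0)$ and that $T(x-sz)-T(x-z)\le D/s$ for all $z\in E$ and $0<s<1$. Then
$$\norm{\mathcal A}_{L^{p_0}(E,{\rm d}S)}\lesssim Q\sigma_0^{-1/2}(\sigma_0D/Q)^\ve .$$
\end{lemma}

\begin{proof}
We work in the frame of $X_0$. For dyadic $r\le\frac18$ let $I_r=[r,8r]$. Let $v^{(l)}_{w,r}(z)$ be the $L^l$-norm, for normalized measure on $I_r$, of $L_w$ minus its mean on $I_r$. Telescoping the means gives
$$\norm{a_w(sz)}_{L^{12/5}_s}\lesssim\sum_rr\,v^{(12/5)}_{w,r}.$$
Given $r$ and $z$, classify the lines by dyadic sizes $u_r\sim u$ and $\tr(n_r+rz)\sim R$, so that $r,u\lesssim R$. Let $f^{(l)}(z)$ be the integral of $r\,v^{(l)}_{w,r}$ over one class.

\emph{Supports.} For a given line, the set of $z$ for which it belongs to the class has measure $O(u/R)$. Indeed, the vectors $n_r+rz$ all have the form $x-w(\tau)$ and have determinant $\sim ru$. By \eqref{N:4} they are comparable to one fixed vector, of trace $\sim R$, and \eqref{N:3} applies.

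\emph{The case $l=3$.} By \eqref{N:9}, \eqref{N:10} and \eqref{N:3}, the integral of $\abs{\Lambda_{w,\zeta}}^3$ over $\{\sigma\gtrsim ru\}$ is $O((ru)^{-1/2})$. The inequalities of Minkowski and H\"older give
\begin{equation}\label{F:1}
\lVert f^{(3)}\rVert_{L^3}\lesssim Q(r/u)^{1/6},\qquad \lVert f^{(3)}\rVert_{L^2}\lesssim Q(r/R)^{1/6}.
\end{equation}

\emph{The case $l=2$.} By \eqref{N:11},
$$\int_{I_r}\abs{L_w}^2\le\frac1{u_r}-\frac1{u_{8r}},\qquad\Bigl\lvert\int_{I_r}L_w\Bigr\rvert^2=\frac{(n_r,n_{8r})}{u_ru_{8r}}.$$
The chord from $w[x-8rz]$ to $w[x-rz]$ has determinant $7r(u_{8r}-u_r)-(n_r,n_{8r})$. Hence
$$\bigl(v^{(2)}_{w,r}\bigr)^2\le\frac{\kappa_w}{7ru_r},$$
where $\kappa_w\le1$ is the quantity $\kappa$ of \S\ref{N:line} for the vertex $x-rz$ and the point $w[x-8rz]$. In particular,
\begin{equation}\label{F:2}
\lVert f^{(2)}\rVert_{L^1}\lesssim Q(r/u)^{1/2}u/R,\qquad\lVert f^{(2)}\rVert_{L^2}\lesssim Q(r/R)^{1/2}.
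\end{equation}

Now let $z\in E$ and set $y=DuR/(rQ)$. Consider the lines in the class with $\kappa_w\ge\kappa$, and apply Lemma \ref{L:order} at the vertex $x-rz$. By its last assertion and the hypothesis on $T_1$, these lines satisfy $\int N_w\d q\le QD/r$. For $\tr n_r\sim\rho\lesssim R$, the direction of $n_r$ is confined to a set of area $O(u/\rho)$. So for any $N>0$ their mass is $O(NuR/\kappa+QD/(rN))$, and it is therefore $O(Q(y/\kappa)^{1/2})$. If $y\le1$ we take $\kappa=y^{1/2}$, and we conclude that
$$f^{(2)}(z)\lesssim Q(r/u)^{1/2}y^{1/4}.$$
With \eqref{F:2} this gives $\lVert f^{(2)}\rVert_{L^2(E)}\lesssim Q(r/R)^{1/2}\min(1,y^{1/8})$.

\emph{Interpolation.} Since $f^{(12/5)}\le(f^{(2)}f^{(3)})^{1/2}$, its norm in $L^2(E)$ is at most a constant times $Q(r/R)^{1/3}\min(1,y^{1/16})$. Define $p_0$ by $1/p_0=(1-\ve)/2+\ve/3$. The first bound in \eqref{F:1} then gives
$$\lVert f^{(12/5)}\rVert_{L^{p_0}(E)}\lesssim Q\Bigl(\frac rR\Bigr)^{1/4}\Bigl(\frac{DuR}{rQ}\Bigr)^\ve\Bigl(\frac ru\Bigr)^{\ve/6}.$$
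Summing over $u\lesssim R$ and then over $R\gtrsim r$ leaves $Q(Dr/Q)^\ve$, which can be summed over $r$.
\end{proof}

\section{Dyadic blocks}\label{D}

In this section and the next we fix one line $w$. The quantities of \S\ref{N:line} are now functions of $(t,\tau)$. Only compact ranges of $t$ and $\tau$ contribute to \eqref{K:9}. Outside these ranges we continue $x$, and modify $w$, so that both are at rest for large positive and negative times. The functions $T$, $\fa$ and $\fc$ are left unchanged.

For dyadic $\sigma$, define $\tau^\sigma(t)$ by $\det(x(t)-w(\tau^\sigma))=\sigma$. In this section $w$, $X$ and $g$ are evaluated at $(t,\tau^\sigma(t))$, and dots denote $t$-derivatives. Thus $(\dot x,X)=(\dot w,X)$. Let $p(t)=x-X/2$ be the midpoint of $x$ and $w$. Choose an increasing sequence $(t_k)_{k\in\Z}$ such that, with $p_k=p(t_k)$ and $X_k=X(t_k)$,
\begin{equation}\label{D:1}
p_{k+1}-p_k-X_k/10\quad\text{is future null or zero.}
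\end{equation}
Such a sequence exists by continuity, and $t_k\to\pm\infty$. We call $[t_k,t_{k+1})$ a \emph{$\sigma$-block}, and write $k(t)$ for the index of the block containing $t$. Put
$$\Delta_{\sigma,k}=T(p_{k+1})-T(p_k),\qquad D_{\sigma,k}=\sum_{j\in\Z}e^{-\gamma\abs j}\Delta_{\sigma,k+j},$$
where $\gamma>0$ is a small absolute constant.

\begin{lemma}\label{L:block}
\emph{(a)} Let $k=k(t)$ and $0<\eta\le\frac12$. Then $p_{k-j}\le w+\eta X$ and $x-\eta X\le p_{k+j}$ for some $j\lesssim\log(1/\eta)$.

\emph{(b)} If $\sigma/4\le\det(x(t)-w(\tau^\sigma(\tilde t)))\le\sigma$, the vector being future timelike, then $\abs{k(t)-k(\tilde t)}\lesssim1$.

\emph{(c)} The integral of $(\dot x+\dot w,g)/\sigma$ over a block is $O(1)$.

\emph{(d)} If $\sigma'\le\sigma$, each $\sigma'$-block meets $O(\log(2\sigma/\sigma'))$ of the $\sigma$-blocks. Moreover,
\begin{equation}\label{D:2}
\sum_{\sigma,k}\frac Q\sigma\,\Phi\Bigl(\frac{\sigma\Delta_{\sigma,k}}Q\Bigr)\lesssim Y^2 .
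\end{equation}
\end{lemma}

\begin{proof}
(a) For $s\le\frac12$, the curves $x-sX$ and $w+sX$ have velocity at least $2s\dot p$. By \eqref{D:1}, the value of $x-sX$ at $t_{k+1}$ is later than that of $x-\frac45sX$ at $t_k$. Iteration gives the second inequality. For the first, argue backwards in the same way, using $X_{k+1}\le X_k+2(p_{k+1}-p_k)\le12(p_{k+1}-p_k)$.

(b) By \eqref{N:4}, the midpoint of $x(t)$ and $w(\tau^\sigma(\tilde t))$ lies between $w+X/8$ and $x-X/8$, both at time $t$ and at time $\tilde t$. Now apply (a).

(c) Take $\sigma=1$. By \eqref{D:1} there is a null vector $\ell$ with $(\ell,X_k)=1$ such that $\int(\dot x+\dot w,\ell)\d t=\frac15$ over the block. Hence $(\ell,X)\sim1$ throughout the block. Let $v=(\dot x,X)=(\dot w,X)$. In the frame of $X(t)$, \eqref{N:2} gives
$$(\dot x+\dot w,g)\lesssim(\dot x+\dot w,\ell)+v\,(g,\ell).$$
The number $(g,\ell)$ is the increment of $(w(\tau'),\ell)$ over $\tau^\sigma(t)\le\tau'\le\tau_0(t)$. The total increment over all $\tau'$ that occur in the block is $O(1)$, since $w(\tau')\le x(t_{k+1})$. So it is enough to fix $\tau'$ and show that $\int v\d t\lesssim1$ over the interval of times in the block for which $\tau'$ is in this range.

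Let $g'=w(\tau')-w(\tau^\sigma(t))$. Then $0\le g'\le X$, so $0\le(g',X)\le2$. In the frame of $X$, both $\dot x$ and $\dot w$ differ from $v\ell/\tr\ell$ by $O(v^{1/2}(\dot x+\dot w,\ell)^{1/2})$. Hence
$$\partial_t(g',X)=-v+(g',\dot x-\dot w)\le-v/2+C(\dot x+\dot w,\ell),$$
and the required bound follows by integration.

(d) Use primes for objects at scale $\sigma'$, and let $j\sim\log(2\sigma/\sigma')$ be large enough. By \eqref{N:4} and (a), at every time $t$ both $p'$ and $p'+X'/10$ lie between $p_{k(t)-j}$ and $p_{k(t)+j}$. A $\sigma'$-block that starts in the $\sigma$-block $k$ therefore ends by the time $t_{k+2j}$, and during it $p'$ stays between $p_{k-j}$ and $p_{k+3j}$. This proves the first claim. It also shows that each of the intervals $I_{\sigma',k'}=(T(p'_{k'}),T(p'_{k'+1}))$ meets $O(j)$ of the intervals $I_{\sigma,k}$, which are disjoint for fixed $\sigma$.

Fix a dyadic $y$, and take any finite family of such intervals with $\abs{I_{\sigma,k}}=\Delta_{\sigma,k}\sim yQ/\sigma$. Let $f$ be the sum of their characteristic functions. Then
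$$\int f^2\lesssim\sum_{\sigma',k'}\abs{I_{\sigma',k'}}\sum_{\sigma\ge\sigma'}\frac{\sigma'}\sigma\log\frac{2\sigma}{\sigma'}\lesssim\int f .$$
As $f$ is supported in $[0,2Y^2]$, it follows that $\int f\lesssim Y^2$. Multiplying by $\varphi(y)$ and summing over $y$ gives \eqref{D:2}.
\end{proof}

Most points of the sphere $S(X)$ also lie between nearby midpoints.

\begin{lemma}\label{L:weight}
Let $k=k(t)$ and $D=D_{\sigma,k}$. There is a function $j\ge1$ on $S(X)$, with integer values, such that
\begin{equation}\label{D:3}
p_{k-j(z)}\le x-sz\le p_{k+j(z)+\lceil C\log(1/s)\rceil}\qquad(0<s\le1).
\end{equation}
The weight $\varpi=e^{\gamma j}$ satisfies
\begin{equation}\label{D:4}
\norm\varpi_{L^2({\rm d}S)}\lesssim1,\qquad\norm{\varpi\mathcal A}_{L^2({\rm d}S)}\lesssim Q\sigma^{-1/2}(\sigma D/Q)^\ve,
\end{equation}
where $\mathcal A$ is formed with $X_0=X$, and $t$ is in the original interval.
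\end{lemma}

\begin{proof}
We work in the frame of $X$. Choose $t_-<t<t_+$ so that the future timelike vectors $x(t_-)-w(\tau^\sigma(t))$ and $x(t)-w(\tau^\sigma(t_+))$ have determinant $\frac12$. By Lemma \ref{L:block}(b), $k(t_\pm)=k+O(1)$. By \eqref{N:4}, the vectors $X(t_\pm)$ are comparable to $I$, and
$$v_+=x(t_+)-x(t),\qquad v_-=w(\tau^\sigma(t))-w(\tau^\sigma(t_-))$$
have traces $\sim1$. Now $v_++sz$ has bounded trace and determinant at least $s(v_+,z)$. Hence
$$x-sz\le x(t_+)-C^{-1}s(v_+,z)X(t_+).$$
In the same way, $x-z\ge w(\tau^\sigma(t_-))+C^{-1}(v_-,X-z)X(t_-)$. So Lemma \ref{L:block}(a) gives \eqref{D:3}, and by \eqref{N:3} the set $\{j=l\}$ has measure $O(e^{-l/C})$.

We have $T(p_{k+l})-T(p_{k-l})\le e^{\gamma l}D$. If $C\gamma\le1$, Lemma \ref{L:field} therefore applies on $\{j=l\}$ with $Ce^{\gamma l}D$ in place of $D$. Use H\"older's inequality on each of these sets and sum over $l$. This gives \eqref{D:4} if $\gamma$ is small in terms of $p_0-2$.
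\end{proof}

\section{The radiative case}\label{R}

The estimate for this case is as follows.

\begin{theorem}\label{T:rad}
For every line $w$ and every $\sigma_1>0$,
\begin{align}
\Bigl\lVert\int\bigl[(\fa+\fc)\abs{e_w}+\fc\,\abs{\Lambda_{w,o}\psi_\zeta}\bigr]\d z\Bigr\rVert_{L^2_t}&\lesssim QY,\label{R:1}\\
\Bigl\lVert\int_{\sigma(z)\le\sigma_1}\abs{\Lambda_{w,o}\psi_\zeta}\d z\Bigr\rVert_{L^2_t}&\lesssim\sigma_1^{1/2}Y.\label{R:2}
\end{align}
\end{theorem}

For dyadic $\sigma$, let $G_\sigma(t)$ be the part of the integral in \eqref{R:1} over the band $\mathcal B=\{\sigma/4<\sigma(z)\le\sigma/2\}$. Fix a block, and write $D=D_{\sigma,k}$ and $y=\sigma D/Q$. We first prove that
\begin{equation}\label{R:3}
\int_{t_k}^{t_{k+1}}G_\sigma^2\d t\lesssim Q^2y^{2\ve}D\min(1,y^{-1/7}).
\end{equation}

We may take $\sigma=1$. Points of $\mathcal B$ have the form $sz'$, with $z'\in S(X(t,\tau^\sigma))$ and $\frac14\le s\le1-\eta(z')$, where $\eta(z')\sim d_2(z')$. We extend $\varpi$ to $\mathcal B$ so that it is constant on generators. By \eqref{N:16}, on each generator in $\mathcal B$ we have
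\begin{equation}\label{R:4}
\norm{\fa+\fc}_{L^{12/5}_s}\lesssim\mathcal A(z'),\qquad\sup_s\fc\lesssim\eta(z')^{-5/12}\mathcal A(z').
\end{equation}
The first bound follows from the maximal theorem and the second from H\"older's inequality, each applied to one line at a time. By \eqref{N:14}, $d^{-6/7}$ has bounded integral on each generator in $\mathcal B$. Hence H\"older's inequality and \eqref{D:4} give
\begin{equation}\label{R:5}
\int_{\mathcal B}\varpi^2(\fa+\fc)^2d^{-1/7}\d z\lesssim Q^2y^{2\ve}.
\end{equation}

We shall use the following fact three times. Suppose that $0\le f\lesssim D$ and $\int f\d S\lesssim Q$, and that the sublevel sets $\{H\le\eta\}$ of a function $H\ge0$ have measure $O(\eta)$. Then
\begin{equation}\label{R:6}
\int H^{-6/7}f\d S\lesssim D\min(1,y^{-1/7}),
\end{equation}
as one sees by splitting at $H=1/y$. By \eqref{D:3} and the flux bound, one admissible function is
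$$f_t(z')=\varpi^{-2}\int_{1/4}^1(\J(x-sz'),z')\d s .$$

\subsection{The second term of $e_w$}

Insert the second term of \eqref{K:10}, and apply the Cauchy-Schwarz inequality with \eqref{R:5} as one factor. The other factor is at most a constant times
$$(\dot x,g(t,\tau^\sigma))\int h(z')^{-6/7}f_t\d S,$$
since $g\le g(t,\tau^\sigma)$ and $h(sz')\sim h(z')$ in $\mathcal B$. Now \eqref{N:3}, \eqref{R:6} and Lemma \ref{L:block}(c) give the bound in \eqref{R:3}.

\subsection{The first term of $e_w$}

We again use \eqref{R:5} as one factor. By \eqref{N:9}, the integral of the other factor over the block is at most a constant times
$$\iiint(\dot w,g)\,d^{-6/7}\varpi^{-2}(\dot x,z)(\J,n)\d S\d t\d\tau .$$
Fix $\tau=\tau^\sigma(\tilde t)$, and let $\tilde X$ and $\tilde g$ be the values of $X$ and $g$ at $(\tilde t,\tau)$. Then $g\le\tilde g$ and $\tilde X/4\le X\le\tilde X$. By the time reverse of \eqref{N:9}, $(\dot x,z)\d S\d t$ is a constant times the measure ${\rm d}n$ on the future cone of $w(\tau)$. Write $n=sn'$, with $n'\in S(\tilde X)$ and $s\sim1$.

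The chords $g_{1/2}$ that occur as $t$ varies all start at $w(\tau)$, and they satisfy $(g_{1/2},\tilde X)\gtrsim1$. Let $g_{\min}$ be their infimum. Then
$$d\gtrsim H(n')=\min\Bigl(\frac{(\dot w,n')}{(\dot w,\tilde X)},\,(g_{\min},n')\Bigr).$$
This function does not depend on $t$, and \eqref{N:3} controls its sublevel sets.

Let $f(n')$ be the integral of $\varpi^{-2}(\J,n')\d s$ over the part of the generator that occurs. Then $\int f\d S\lesssim Q$, by the flux bound. By \eqref{D:3}, the points where $j=l$ lie between $p_{k-l}$ and $p_{k+l+C}$, so they contribute $O(e^{-2\gamma l}e^{\gamma l}D)$ to $f$. Thus $f\lesssim D$, and \eqref{R:6} applies. Finally, $\int(\dot w,\tilde g)\d\tau\lesssim1$ by parts (b) and (c) of Lemma \ref{L:block}. This gives the bound in \eqref{R:3}.

\subsection{The terms with $\Lambda_{w,o}$}

By \eqref{N:9} and \eqref{N:10}, on each generator in $\mathcal B$,
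$$\int\abs{\Lambda_{w,o}}^2\d s\lesssim\int(\dot w,\dot x)\d\tau\le(\dot x,g(t,\tau^\sigma)).$$
So by \eqref{R:4},
$$\int_{\mathcal B}\fc\,\abs{\Lambda_{w,o}\psi_\zeta}\d z\lesssim(\dot x,g(t,\tau^\sigma))^{\frac12}\int\varpi\mathcal A\,\eta^{-5/12}f_t^{1/2}\d S .$$
Since $\frac56<\frac67$, we conclude by \eqref{D:4}, \eqref{R:6} and Lemma \ref{L:block}(c). The proof of \eqref{R:3} is complete.

Without the factor $\fc$, the same argument bounds the square of the $L^2_t$-norm on a block by $C\sigma D_{\sigma,k}$. Since $\sum_kD_{\sigma,k}\lesssim Y^2$, this proves \eqref{R:2}.

\subsection{Summation over the scales}

Let $D_\sigma(t)=D_{\sigma,k(t)}$ and
$$y_\sigma(t)=\frac\sigma Q\sum_{\sigma'\le\sigma}\Bigl(\frac{\sigma'}\sigma\Bigr)^{\frac12}D_{\sigma'}(t),\qquad
y_{\sigma,k}=\sup_{t_k\le t<t_{k+1}}y_\sigma(t).$$
Terms with $D_\sigma(t)=0$ vanish and are omitted. Since $y_{2\sigma}\ge\sqrt2\,y_\sigma$, we have $\sum_\sigma\varphi(y_\sigma(t))\lesssim1$. Hence
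$$\Bigl(\sum_\sigma G_\sigma\Bigr)^2\lesssim\sum_\sigma\frac{G_\sigma^2}{\varphi(y_\sigma)}.$$
On a block we have $y\le y_\sigma(t)\le y_{\sigma,k}$, so that $1/\varphi(y_\sigma)\le\max(y^{-\ve},y_{\sigma,k}^\ve)$. As $4\ve<\frac17$, \eqref{R:3} implies
\begin{equation}\label{R:7}
\int\Bigl(\sum_\sigma G_\sigma\Bigr)^2\d t\lesssim Q^2\sum_{\sigma,k}\frac Q\sigma\Phi(y_{\sigma,k}).
\end{equation}
From the definitions,
$$y_{\sigma,k}\lesssim\sup_{\sigma'\le\sigma}\ \sup_{k',j}\Bigl(\frac\sigma{\sigma'}\Bigr)^{\frac58}e^{-\gamma\abs j/2}\,\frac{\sigma'\Delta_{\sigma',k'+j}}Q,$$
where $k'$ runs over the $\sigma'$-blocks that meet the $\sigma$-block $k$. Therefore
$$\frac Q\sigma\Phi(y_{\sigma,k})\lesssim\sum_{\sigma'\le\sigma}\sum_{k',j}\Bigl(\frac{\sigma'}\sigma\Bigr)^{\frac14}e^{-\gamma\abs j/4}\,\frac Q{\sigma'}\Phi\Bigl(\frac{\sigma'\Delta_{\sigma',k'+j}}Q\Bigr).$$
By Lemma \ref{L:block}(d), the right hand side of \eqref{R:7} is $O(Q^2Y^2)$. Theorem \ref{T:rad} is proved.

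\section{The Coulomb case}\label{C}

Here the estimate is as follows.

\begin{theorem}\label{T:coul}
We have $\bigl\lVert\int\fc^2\abs{\psi_o}\d z\bigr\rVert_{L^2_t}\lesssim Q^2Y$.
\end{theorem}

In \S\ref{R} the trace norm was applied mainly to $\psi$. Now we apply it to the sources, and use only the charge of $\psi$. We shall define a weight $U=\int U_w\d q$ on each cone such that
\begin{equation}\label{C:1}
\iint U\,(\J,\dot x)\d z\d t\lesssim Q^2Y^2,\qquad\sup_t\int\frac{\fc^4}U\d z\lesssim Q^2 .
\end{equation}
The theorem then follows from the Cauchy-Schwarz inequality.

\subsection{The weight}

For $j\in\Z$ let $\kappa_j=\min(1,2^j)$. Let $\log\lambda_j=2^j/10$ if $j\le0$, and $\log\lambda_j=(j+1)/10$ if $j\ge0$. Given $t$ and $w$, let $\tau_j$ and $X_j$ be the values of $\tau$ and $X$ at which $\lambda=\lambda_j$. Put
$$\mathcal C_{w,j}=\mathcal C_w\cap\{\lambda_j<\lambda\le\lambda_{j+1}\}.$$

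This set lies in a thin layer along $S(X_{j+1})$. Indeed, take $z\in\mathcal C_{w,j}$. In the frame of $X$, the matrix $P=I-X_{j+1}^{-1}$ satisfies $0\le P\le I$ and $\mu^*P\mu=1-\lambda/\lambda_{j+1}\le\kappa_j/10$. So $\zeta^*P\zeta\le\kappa_j/5+2h\le\kappa_j/2$, by \eqref{N:15}. That is,
\begin{equation}\label{C:2}
1-\kappa_j/2\le\tr(X_{j+1}^{-1}z)\le1\qquad\text{on }\mathcal C_{w,j}.
\end{equation}

For $z\in\mathcal C_{w,j}$, let the \emph{depth} $\eta_w(z)$ be the length of $\{s\le1\colon sz\in\mathcal C_{w,j}\}$. It is positive almost everywhere, and it is $O(\kappa_j)$. We define
$$U_w(z)=N_{w,j}\Bigl(\frac{\eta_w(z)}\lambda\Bigr)^\ve\quad\text{on }\mathcal C_{w,j},\qquad
N_{w,j}=\int_1^{\lambda_j}(\J(x-sn_0),n_0)\d s,$$
and we set $U_w=0$ outside $\mathcal C_w$.

\subsection{The first estimate in \eqref{C:1}}

By \eqref{N:7} it suffices to fix two lines $w,w'$ and prove that $\int\Theta\,U_w(z)\d t\lesssim Y^2$. Here $y=w'[x]$, $z=x-y$ and $\Theta=\Theta_{w'}$.

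The Stieltjes measure of $\tau'\mapsto T_0(w(\tau'))$ has total mass at most $Y^2$. By Lemma \ref{L:order}, it gives $[\tau_j,\tau_0]$ mass at least $N_{w,j}$. So we may fix a point $p=w(\tau')$ and show that
\begin{equation}\label{C:3}
\int\Theta\,(\eta_w/\lambda)^\ve\d t\lesssim1,
\end{equation}
where the integral is over the times at which $z\in\mathcal C_{w,j}$ and $\tau_j\le\tau'\le\tau_0$ for some $j$.

Put $X'=x-p$ and $s=\det X'/(X',z)$, so that $x-sz$ lies on the future cone of $p$. Since $X'\le X_j$, we have $1-s\gtrsim\eta_w$.

\subsubsection{The subcase $s\ge1/(20\lambda)$}

Here $\eta_w/\lambda\lesssim s(1-s)$. Differentiate the relation $\det(X'-sz)=0$ and use Lemma \ref{L:ruled}. This shows that $\dot s\ge s(1-s)\Theta$ on the whole time interval where $0<s<1$. So the contribution to \eqref{C:3} is at most a constant times $\int_0^1(s(1-s))^{\ve-1}\d s$.

\subsubsection{The subcase $s<1/(20\lambda)$}

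Work in the frame of $X$, in a basis where $X'=\operatorname{diag}(l_1,l_2)$ with $1\ge l_1\ge l_2$. Since $X'\ge n_0=m/\lambda$, we have $l_1\ge1/\lambda$ and $\abs{\mu^2}^2\le\lambda l_2$. From
$$\frac1s=\frac{\abs{\zeta^1}^2}{l_1}+\frac{\abs{\zeta^2}^2}{l_2}\ge5\lambda$$
we get $\abs{\zeta^2}^2\ge4\lambda l_2\ge4\abs{\mu^2}^2$. But $\abs{\zeta^2}\le\abs{\mu^2}+h^{1/2}$, so $\abs{\zeta^2}^2\le4h$, and also $l_2<l_1$. Now $(\dot w,n)=\zeta^*\dot w\zeta$, and $h\tr\dot w\le c_0(\dot w,n)$ on $\mathcal C_w$. We conclude that
\begin{equation}\label{C:4}
(\dot w,n)\lesssim\dot w_{11}.
\end{equation}

We use \eqref{C:4} in two ways. First keep $t$ fixed and move along the generator. By \eqref{C:2}, the condition $1/s\ge5\lambda$ holds at all points of $\mathcal C_{w,j}$ between $0$ and $z$, so \eqref{C:4} holds there too. Since $\partial_\tau\log l_1=\dot w_{11}\ge0$, \eqref{N:9} gives $\log(1/l_1)\gtrsim\eta_w$. Hence
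$$\eta_w/\lambda\lesssim l_1(1-l_1).$$

Next let $t$ vary, with $w(\tau)=w[y(t)]$. On the time interval where $w(\tau)\le p\le x$, the eigenvalues are nondecreasing, because
$$\dot l_i=(1-l_i)\dot x_{ii}+l_i\dot w_{ii}\dot\tau .$$
We have $(\dot y,z)=(\dot x,z)$ and $(\dot y,n)=(\dot w,n)\dot\tau$. So \eqref{N:2} and \eqref{C:4} give
$$\Theta\le2(\dot w,n)\dot\tau+2(\dot x,n)\lesssim\dot w_{11}\dot\tau+\dot x_{11}+\dot x_{22}\lesssim\frac{\dot l_1}{l_1(1-l_1)}+\dot l_2 .$$
Multiplying by $(l_1(1-l_1))^\ve$ and integrating, we obtain \eqref{C:3}.

\subsection{The second estimate in \eqref{C:1}}

Fix $t$, $j$ and a dyadic $\eta\lesssim\kappa_j$. Abbreviate $\kappa=\kappa_j$ and $N_w=N_{w,j}$. By Lemma \ref{L:order}, $N_w>0$ for almost every $w$. Say that $w$ is \emph{active} at $z$ if $z\in\mathcal C_{w,j}$ and $\eta_w(z)\sim\eta$, and put
$$\fc'(z)=\int_{\text{active}}(z,n_0)^{-1/2}\d q,\qquad U'(z)=\int_{\text{active}}N_w\d q .$$
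We claim that
\begin{equation}\label{C:5}
\int\frac{\fc'^4}{U'}\d z\lesssim Q^2\eta^{1/9-\ve}.
\end{equation}
This is enough. By \eqref{N:13}, the active lines contribute $O(\lambda_j^{-1/2}\fc')$ to $\fc$, and we have $U\gtrsim(\eta/\lambda_j)^\ve U'$. So their contribution has norm $O((Q^2\lambda_j^{\ve-2}\eta^{1/9-2\ve})^{1/4})$ in $L^4({\rm d}z/U)$. This can be summed over $\eta\lesssim\kappa_j$ and $j\in\Z$.

\subsubsection{A pointwise bound}

Write $z=rP_\omega$, $n_0=\rho_wP_{\omega_w}$ and $\theta_w^2=(P_\omega,P_{\omega_w})$. Classify the active lines by dyadic sizes
$$(z,n_0)^{1/2}=(r\rho_w)^{1/2}\theta_w\sim L,\qquad N_w\sim N,\qquad\rho_w\theta_w\sim B .$$
Let $q_L$, $q_{L,N}$ and $q_{L,N,B}$ be the corresponding masses. Then
\begin{align*}
\fc'^4&\lesssim Q^{4\ve}\sup_L\frac{q_L^{4-4\ve}}{L^4},&
q_L^{4-4\ve}&\lesssim U'\sup_N\frac{q_{L,N}^{3-4\ve}}N,&
q_{L,N}^{3-4\ve}&\lesssim\sum_B\frac{q_{L,N,B}^{3-4\ve}}{\varphi(NB^2/Q)}.
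\end{align*}
For the first inequality, bound $q_L$ by means of the supremum when $L$ is small and by $Q$ when $L$ is large, and sum two geometric series. The second is proved in the same way, using $q_{L,N}\lesssim U'/N$. The third is H\"older's inequality. Together they give
\begin{equation}\label{C:6}
\frac{\fc'^4}{U'}\lesssim Q^{4\ve}\sum_{L,N,B}\frac{q_{L,N,B}^{3-4\ve}}{L^4N\varphi(NB^2/Q)}.
\end{equation}

\subsubsection{Localization}

Given $r$, the pair $(L,B)$ determines the dyadic sizes $(\rho,\theta)$ of $(\rho_w,\theta_w)$ up to boundedly many choices, and conversely. Moreover,
$$L^{-4}\d z\sim B^{-2}\d\pi,\qquad\text{where }{\rm d}\pi=\frac{{\rm d}r}r\frac{{\rm d}\omega}{\theta^2}.$$
Cover $\mathbb S^2$ by boundedly overlapping caps $\Omega$ of radius $\theta$, and let $\Omega^*$ be a fixed large dilate of $\Omega$. Let $\mathcal F$ be the family of lines with $N_w\sim N$, $\rho_w\sim\rho$ and $\omega_w\in\Omega^*$. Denote its mass by $Q_{\mathcal F}$, and the mass of its active part by $q_{\mathcal F}(z)$. By \eqref{C:6}, with $B=\rho\theta$,
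\begin{equation}\label{C:7}
\int\frac{\fc'^4}{U'}\d z\lesssim\sum_{N,\rho,\theta,\Omega}\frac{Q^{4\ve}Q_{\mathcal F}^{1-4\ve}}{NB^2\varphi(NB^2/Q)}\int_{\omega\in\Omega}q_{\mathcal F}^2\d\pi .
\end{equation}
On each generator, a line is active on a set of length $O(\eta)$. From this and Lemma \ref{L:order},
\begin{equation}\label{C:8}
\int q_{\mathcal F}^2\d\pi\lesssim\eta\,Q_{\mathcal F}^2,\qquad Q_{\mathcal F}\lesssim NB^2/\kappa .
\end{equation}

\subsubsection{Transversality of the layers}

We need the further bound
\begin{equation}\label{C:9}
\int q_{\mathcal F}^2\d\pi\lesssim\kappa^{1/8}Q_{\mathcal F}NB^2 .
\end{equation}
The function $V_w(\omega)=\tr(X_{j+1}^{-1}P_\omega)$ is positive and affine in $\omega$, and it satisfies $V_w(\omega_w)=1/(\lambda_{j+1}\rho_w)$. Any affine function $V\not\equiv0$ on the sphere satisfies
\begin{equation}\label{C:10}
\Bigl\lvert\Bigl\{\omega\in\Omega^*\colon\abs V\le\delta\sup_{\Omega^*}\abs V\Bigr\}\Bigr\rvert\lesssim\delta^{1/2}\abs{\Omega^*}.
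\end{equation}
In stereographic coordinates this is the usual sublevel estimate for quadratic polynomials.

Fix $w\in\mathcal F$ and let $W=\sup_{\Omega^*}V_w$. By \eqref{C:2}, a line $w'$ can be active together with $w$ only in directions where $\abs{V_w-V_{w'}}\lesssim\kappa W$. Call $w'$ \emph{transversal} if these directions fill a fraction at most $\kappa^{1/4}$ of $\Omega^*$. The common active set then has $\pi$-measure $O(\kappa^{5/4})$, and in any case it has measure $O(\kappa)$.

If $w'$ is not transversal, \eqref{C:10} gives $\abs{V_w-V_{w'}}\lesssim\kappa^{1/2}W$ on all of $\Omega^*$. In particular,
$$\Bigl\lvert V_w(\omega_{w'})-\frac1{\lambda_{j+1}\rho_{w'}}\Bigr\rvert\lesssim\kappa^{1/2}W .$$
There are two possibilities.
\begin{itemize}
\item If $\lambda_{j+1}\rho W\le\kappa^{-1/4}$, then $\omega_{w'}$ determines $\rho_{w'}$ up to an error $O(\kappa^{1/4}\rho)$.
\item Otherwise $V_w(\omega_{w'})\lesssim\kappa^{1/4}W$, so by \eqref{C:10} the direction $\omega_{w'}$ is confined to a fraction $O(\kappa^{1/8})$ of $\Omega^*$.
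\end{itemize}
In both cases Lemma \ref{L:order} shows that the lines that are not transversal have mass $O(\kappa^{1/8}NB^2/\kappa)$. Integrating over $w'$ and $w$, and using the second bound in \eqref{C:8}, we obtain \eqref{C:9}.

\subsubsection{Summation}

Let $y=NB^2/Q$. Since $\min(\eta/\kappa,\kappa^{1/8})\le\eta^{1/9}$, the bounds \eqref{C:8} and \eqref{C:9} imply
$$\int q_{\mathcal F}^2\d\pi\lesssim Q_{\mathcal F}NB^2\min\Bigl(\eta^{1/9},\frac\eta y\Bigr),\qquad\frac{Q_{\mathcal F}}Q\lesssim\min\Bigl(1,\frac y\eta\Bigr).$$
For fixed $y$, each line belongs to boundedly many of the families $\mathcal F$, because it determines $N$ and $\rho$, and hence $\theta$. So the right hand side of \eqref{C:7} is at most a constant times
$$Q^2\sum_y\min\Bigl(1,\frac y\eta\Bigr)^{1-4\ve}\min\Bigl(\eta^{1/9},\frac\eta y\Bigr)\frac1{\varphi(y)}\lesssim Q^2\eta^{1/9-\ve}.$$
This is \eqref{C:5}, and Theorem \ref{T:coul} is proved.

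\section{Conclusion of the proof}\label{Z}

Write $\Psi=(\Psi_R,\Psi_L)$, and set $\psi^+=\Psi_R$ and $\psi^-=i\boldsymbol\sigma^2\overline{\Psi_L}$. Then
$$J=2\sum_\pm\psi^\pm(\psi^\pm)^* .$$
The field $\psi^\pm$ solves \eqref{K:1} with the potential $\mp A$ and the source $M_\pm\psi^\mp$, where $\abs{M_\pm}=M/2$.

\subsection{Proof of Theorem \ref{T:trace}}

Let $\delta>0$ be small, and let $t_*-\delta/2<t'<t_*$. Denote by $Y(t')<\infty$ the trace norm of $J$ on $[0,t']$. Constants $C'$ may depend on the solution, and constants $C_\delta$ may depend also on $\delta$. Neither depends on $t'$ or on the curve chosen below.

It suffices to estimate $\int(J,\dot x)\d t$ for a smooth timelike curve $x(t)$, $t_*-\delta/2\le t\le t'$, that meets the support of $J$. Down to the time $t_*-\delta$, the past cones of its points lie in a space-time ball $\mathcal O$ of radius $O(\delta)$.

\subsubsection{Reduction to the setting of \S\ref{N:setting}}

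The solution exists for small negative times. Choose a smooth function $\vartheta$, with values in the interval of existence, such that $0\le\vartheta'\le1$, $\vartheta(t)=t$ for $t\ge0$, and $\vartheta$ is constant for $t\le-1$. Replace $J$ by the current with components $J^0(\vartheta(t),\cdot)$ and $\vartheta'(t)J^j(\vartheta(t),\cdot)$. For $t\le-2$, let this static charge distribution dilate slowly as $t$ decreases, at a constant rate in the distant past. We obtain a smooth conserved causal extension of $J$ to $t<t_*$. Its density is $O(\abs t^{-3})$, so its trace norm on $t\le0$ is finite.

For $t\ge0$, the difference between $A$ and the retarded potential of $J$ solves the free wave equation with smooth data. It is therefore smooth beyond $t_*$. Put it in the radial gauge at the center of $\mathcal O$, and cut it off at scale $\delta$. We get a potential $A'$, supported in $2\mathcal O$, with $\abs{\partial^2A'}\le C'/\delta$. The field ${\rm d}A'$ is the retarded field of its own Maxwell current $J'$. This current is conserved, supported in $2\mathcal O$, and bounded by $C'/\delta$. Thus, in $\mathcal O$, the field $F$ is the retarded field of $J^\sharp=J+J'$.

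Choose a smooth static current $J_2$, supported in a fixed ball, with charge at most $C'\delta^2$. Take its density large enough on $2\mathcal O$, and positive near the support of $J$, so that $J_1=J^\sharp+J_2$ is future timelike wherever it is nonzero. Let $J_2$ dilate along with $J$ in the past. The integral curves of $J_1$ and of $J_2$, weighted by charge and given the signs $+$ and $-$ respectively, form a family as in \S\ref{N:setting}. For small $\delta$ we have
$$\J=J_1+J_2\ge J,\qquad Q\le2Q_0,\qquad Y\le Y(t')+C_\delta .$$

\subsubsection{The source terms}

Let $\chi(t)$ be a smooth cutoff that vanishes for $t\le t_*-\delta$ and equals $1$ for $t\ge t_*-\delta/2$. We apply Theorem \ref{T:rep} to $\psi=\chi\psi^\pm$, which satisfies \eqref{N:6}. Only the values of $\psi$ in $\mathcal O$ enter. With $\psi'=\chi\psi^\mp$, the source is $f=M_\pm\psi'+f^0$, where $f^0$ comes from the derivative of $\chi$.

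The term $f^0$ is supported in $t\le t_*-\delta/2$. There $f^0$, its covariant derivative and $\abs\zeta\abs{\Lambda_o}$ are bounded by $C_\delta$. Also, $\sigma=(z,X)\le C'\delta$ on the support of $\psi$, for every line. So \eqref{N:9} and \eqref{N:13} give
$$\int_{\sigma\le C'\delta}\abs{a_w}\d z\lesssim\int_0^{C'\delta}\sigma^{-1/2}\d\sigma .$$
Hence $\abs{I_{f^0}}\le C_\delta$.

For the mass term, the equation for $\psi'$, whose source we call $f'$, gives together with \eqref{K:4}
$$D_{oo^*}\overline{\psi'_\zeta}-i\bar a\varrho\,\overline{\psi'_o}=-\eth_o\overline{\psi'_o}-\bar\varrho f'_o .$$
After division by $\bar\varrho$, the first term on the right has integral zero. Thus
$$\abs{I_f}\lesssim C_\delta+M^2\int\abs{\psi_o}\d z+M\iint\abs{\Lambda_{w,o}\psi'_\zeta}\d z\d q .$$
The translates of $x(t)$ are causal curves, so the second term has $L^2_t$-norm $O(M^2\delta^2Y)$. By \eqref{R:2}, the norm of the third is at most $C'MQ\delta^{1/2}Y$.

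\subsubsection{The a priori bound}

Write $\dot x$ as a sum of two matrices $oo^*$. Then $(J,\dot x)$ is a sum of terms $2\abs{\psi^\pm_o}^2$. We combine \eqref{K:2}, \eqref{K:8} and \eqref{K:9} with Theorems \ref{T:rad} and \ref{T:coul}, and take the supremum over the curves $x$. This gives
$$Y(t')\le C_\delta+\bigl[C(Q_0+Q_0^2)+C'\delta^{1/2}\bigr]Y(t'),$$
where $C$ is absolute. Choose first $Q_0$ and then $\delta$ so that the bracket is at most $\frac12$. Then $Y(t')\le2C_\delta$ for all $t'<t_*$, and Theorem \ref{T:trace} follows.

\subsection{Proof of Theorem \ref{T:cont}}

Let $Y$ now be the trace norm of $J$ on $[0,t_*)$. We work on $[t_*-\delta,t']$ with a new $\delta$, and set $J=0$ at other times.

Let $V$ be a smooth future causal field with compact support in space. Then for every translation $z$,
\begin{equation}\label{Z:1}
\int(V(x),J(x+z))\d x\lesssim Y^2\Bigl(\int V^0(t_*-\delta,\cdot)+\norm{\partial_\mu V^\mu}_{L^1}\Bigr).
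\end{equation}
Indeed, the function $T_0$ associated with $J(\cdot+z)$ takes values in $[0,Y^2]$. It satisfies $\partial_vT_0\ge(J(\cdot+z),v)$ in the sense of distributions for all $v\ge0$. Mollify, take $v=V(x)$, and integrate by parts.

Let $\upsilon^\pm=\partial_j\psi^\pm$ and $V=2\sum_\pm\upsilon^\pm(\upsilon^\pm)^*$. By the differentiated Dirac equation,
$$\abs{\partial_\mu V^\mu}\lesssim\sum_\pm\abs{(\partial_jA)(\psi^\pm(\upsilon^\pm)^*)}.$$
The contribution to $\partial_jA$ of the data and of the current before $t_*-\delta$ is bounded. The rest is $c\int(\partial_jJ(x-z),\cdot)\d z$, taken over $z^0\le\delta$. Put $y=x-z$ and omit the signs. By \eqref{N:1}, the resulting integrand is bounded by terms
$$\abs{\ip{\upsilon(y)}{\psi(x)}\ip{\psi(y)}{\upsilon(x)}}+\abs{\ip{\upsilon(x)}{\psi(x)}\ip{\upsilon(y)}{\psi(y)}}.$$
The square of each factor is controlled by \eqref{Z:1}. With $I=\norm{\partial_\mu V^\mu}_{L^1}$, and since $\norm{\upsilon(t)}_{L^2}^2\le C_\delta+I$, we get
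$$I\le C_\delta(1+I)^{1/2}+C\delta^2Y^2(C_\delta+I).$$
If $\delta Y$ is small, this bounds $I$ independently of $t'$. Hence $\Psi$ is bounded in $H^1$ on $[0,t_*)$.

It follows that $J$ is bounded in $H^{1/2}$, and so $A$ is bounded in $H^{3/2}$. Sobolev's inequality and the fractional Leibniz rule give
\begin{align*}
\partial_t\lVert\nabla^2\Psi\rVert_{L^2}&\lesssim\norm A_{H^{5/2}}\norm\Psi_{H^1}+\norm A_{H^{3/2}}\norm\Psi_{H^2},\\
\norm J_{H^{3/2}}&\lesssim\norm\Psi_{H^1}\norm\Psi_{H^2}.
\end{align*}
By the energy estimate for $A$ and Gronwall's lemma, $(\Psi,A)$ is bounded in $H^2\times H^{5/2}$, and hence in $L^\infty$. The nonlinearities in \eqref{MD} contain no derivatives, so all higher Sobolev norms stay bounded as well, and the solution continues past $t_*$. This proves Theorem \ref{T:cont}, and with it Theorem \ref{T:main}.

\end{document}
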